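\documentclass[11pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{cit}{}

\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\cm}{P_{\rm CM}}
\newcommand{\hb}{P_{\rm HB}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Rapid mixing of Chayes--Machta dynamics\\ for cluster weights below two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
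The Chayes--Machta (CM) dynamics extends the Swendsen--Wang dynamics to
random-cluster models with real cluster weight $q$. For $1<q<2$ we show that its
relaxation time is $O(n^{\gamma(q)})$ on every graph with $n$ vertices, uniformly
in the edge parameters. The exponent $\gamma(q)$ is explicit, is smaller than
$1/3$, and tends to $0$ as $q\downarrow1$. On planar graphs the same exponent
bounds the mixing time from every initial state, at all temperatures including
the critical one.

The heat-bath dynamics inherits these bounds, with an extra factor equal to the
number $m$ of edges. Started from the empty configuration, it is close to
equilibrium after $O(mn^{\gamma(q)})$ steps on any graph.
\end{abstract}

\tableofcontents

\chapter{Introduction and results}

Let $G=(V,E)$ be a finite graph with $n$ vertices and $m\ge1$ edges. The
\emph{random-cluster model} with cluster weight $q$ and edge parameters
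$p_e\in(0,1)$ gives a set $A\subset E$ of \emph{open} edges the probability
\[
\mu(A)=\frac1Z\,q^{c(A)}\prod_{e\in A}p_e\prod_{e\notin A}(1-p_e),
\]
where $c(A)$ counts the connected components, or \emph{clusters}, of $(V,A)$.
For integer $q$ it encodes the Potts model, and the Swendsen--Wang (SW) dynamics
is the usual way to sample from it.

For real $q\ge1$ this role is taken by the \emph{Chayes--Machta $($CM$)$
dynamics} \cite{CM}. In one step, every cluster is declared active with
probability $1/q$, and then every edge between active vertices is resampled
independently with probability $p_e$ of being open. For $q=2$ this is the SW step
restricted to one of the two colours. The local alternative is the
\emph{heat-bath $($HB$)$ dynamics}, which resamples one random edge. We write
$\cm$ and $\hb$ for the transition matrices and $\lambda(P)$ for the spectral gap.

Ullrich \cite{U} proved rapid mixing of SW on the square lattice by comparison
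with local dynamics. He also raised the question whether SW is rapidly mixing on
arbitrary graphs for $q=2$, and noted the absence of mixing results for
non-integer $q$. Guo and Jerrum \cite{GJ} answered the question for $q=2$. For
$q>2$ the dynamics can be exponentially slow. In the range $1<q<2$ we know of no
published polynomial bound on general graphs, and the published bound for the
critical square lattice is quasi-polynomial. Beyond polynomiality, one wants to
know how much a cluster algorithm can slow down at a phase transition. For $q=2$,
Peres conjectured that $O(n^{1/4})$ steps always suffice (see \cite{GJ}).

We give sublinear bounds with an explicit exponent. For $1<q<2$ let $r=r(q)$ be
the unique number in $(2,3)$ with
\begin{equation}\label{eq:r}
\int_0^\infty\left(\frac{q^2e^x}{(1+(q-1)e^x)^2}-1\right)x^{1-r}\,dx=0,
\qquad\text{and put}\qquad \gamma=\gamma(q)=1-\frac2r .
\end{equation}
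The function $\gamma$ increases from $0$ at $q=1$ to $1/3$ at $q=2$
(Lemma~\ref{lem:exponent}). Numerically,
\[
\gamma(1.1)\approx0.10,\qquad\gamma(1.25)\approx0.17,\qquad
\gamma(1.5)\approx0.246,\qquad\gamma(1.9)\approx0.32,
\]
so the exponent is below $1/4$ for $q\le3/2$. Throughout the paper $q\in(1,2)$ is
fixed, and $c,C,C_0,\dots$ are positive constants that depend only on $q$.

The first main result needs no assumption on the graph or the temperature.

\begin{cit}[Theorem~\ref{th:gap}]
For every graph and all edge parameters,
\[
\lambda(\cm)\ge c\,n^{-\gamma}\qquad\text{and}\qquad
\lambda(\hb)\ge c\,m^{-1}n^{-\gamma}.
\]
\end{cit}

The usual passage from spectral gap to mixing time costs a factor
$\log(1/\mu_{\min})$, which is typically of order $m$. The next two results avoid
this loss. They contain only the additive term
\[
\mathcal L:=\log\bigl(2+\log(1/\mu_{\min})\bigr),\qquad
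\mu_{\min}:=\min_A\mu(A).
\]
If all $p_e$ equal $p$, then
$\mathcal L\le\log\bigl(2+n+m\log\frac1{p(1-p)}\bigr)$.

\begin{cit}[Theorem~\ref{th:empty}]
On every graph, the HB dynamics started from $\varnothing$ is within total
variation distance $\eps\in(0,1)$ of $\mu$ after
$Cm\bigl((n/\eps^2)^\gamma+\mathcal L\bigr)$ steps.
\end{cit}

In two dimensions the initial state is arbitrary.

\begin{cit}[Theorem~\ref{th:planar}]
For every connected planar graph and all edge parameters,
\[
\tmix(\cm)\le C\,(m^\gamma+\mathcal L)\qquad\text{and}\qquad
\tmix(\hb)\le C\,m\,(m^\gamma+\mathcal L).
\]
\end{cit}

In particular, the CM dynamics on the critical $L\times L$ square lattice mixes
in $O(L^{2\gamma})$ steps, and $2\gamma<2/3$.

All three theorems follow from one entropy inequality
(Theorem~\ref{th:entropy}). We reveal a configuration one edge at a time and
compare a given distribution $\rho$ with a one-parameter family of measures. These
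measures arise from $\mu$ by turning part of each edge weight into an external
field. One member of the family follows $\rho$ whenever $\rho$ opens fewer edges
than $\mu$. We test it against a heavy-tailed mixture of members with the opposite
field. The linear terms are controlled by the entropy that one CM step removes,
and the quadratic terms cancel. The remainder has a good sign because a cluster
is active with probability greater than $1/2$. Equation~\eqref{eq:r} identifies
the heaviest tail for which this sign survives.

The results have two limitations. They do not settle Peres's conjecture, because
the constants degenerate as $q\uparrow2$ and the Ising case is excluded. On
non-planar graphs the exponent $\gamma$ is obtained for the spectral gap and for
HB started from $\varnothing$, but not for the mixing time from the worst state.
We also do not claim that $\gamma(q)$ is optimal.

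\chapter{Detailed introduction}

This chapter fixes notation, collects the facts we use, and describes earlier
work. Loops and parallel edges are allowed.

\section{Spectral gap, mixing time and entropy}

The spectral gap of a reversible chain is one minus the largest modulus of a
non-trivial eigenvalue. The mixing time $\tmix$ is the first time at which the
total variation distance to equilibrium is at most $1/(2e)$ from every state.
Expectations under a measure $\rho$ are written $\rho[\,\cdot\,]$. We put
\[
H(\rho):=\sum_A\rho(A)\log\frac{\rho(A)}{\mu(A)},\qquad
\kl(a\|b):=a\log\frac ab+(1-a)\log\frac{1-a}{1-b}.
\]
Pinsker's inequality says that $2\|\rho-\mu\|_{\rm TV}^2\le H(\rho)$. Our entropy
inequalities will be converted into time bounds as follows.

\begin{lemma}\label{lem:iterate}
Let $M,N\ge1$. Suppose that non-negative sequences $(H_t)$ and $(I_t)$ satisfy
\[
H_{t+1}\le H_t-I_t/M\qquad\text{and}\qquad
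H_t\le C_0\bigl(I_t/\delta+N\delta^{1/\gamma}\bigr)\quad\text{for all }\delta\in(0,1].
\]
If $0<\eps\le1$ and $t\ge CM\bigl((N/\eps)^\gamma+\log(2+H_0)\bigr)$, then
$H_t\le\eps$.
\end{lemma}

\begin{proof}
The choice $\delta=\min\{1,(H_t/2C_0N)^\gamma\}$ gives $I_t\ge\delta H_t/(2C_0)$.
Hence $H_t$ spends at most $CM\max\{1,(N/x)^\gamma\}$ steps in an interval
$(x,2x]$. Sum over $x=2^k\eps$, $k\ge0$, with $x<H_0$.
\end{proof}

\section{The models}

Put $v_e:=p_e/(1-p_e)$. Since $q\ge1$, the measure $\mu$ satisfies the FKG
inequality. Conditioning on the states of some edges gives the random-cluster
measure of the minor in which the open ones are contracted and the closed ones
deleted; see \cite[Ch.~3]{Gr}.

Let $S$ be the set of active vertices and $E(S)$ the set of edges with both ends
in $S$. The joint law $\nu$ of $(A,S)$ is supported on pairs in which $S$ is a
union of clusters, and there
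\[
\nu(A,S)\;\propto\;(q-1)^{\#\{\text{clusters outside }S\}}\prod_{e\in A}v_e .
\]
Thus for every edge $e$, every $S$ with $e\in E(S)$, and every $A\not\ni e$,
\begin{equation}\label{eq:insert}
\nu(A\cup e,S)=v_e\,\nu(A,S).
\end{equation}
A fixed vertex is active with probability $1/q$ whatever $A$ is. Conditioning on
this event therefore leaves the law of $A$ unchanged.

The following monotonicity is due to Kahn and Weininger \cite{KW}. We include a
proof in the form needed here.

\begin{lemma}\label{lem:KW}
Let $e$ be an edge at a vertex $g$ and let $F$ be an increasing function of $S$.
Then
\[
\nu[F(S)\mid g\in S,\ e\in A]\;\ge\;\nu[F(S)\mid g\in S,\ e\notin A].
\]
\end{lemma}

\begin{proof}
We use induction on the number of edges, for an arbitrary activation probability
in $(0,1)$. Exchanging $S$ with its complement shows that the statement also gives
the reverse inequality with $g\notin S$ in place of $g\in S$. For a loop there is
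nothing to prove, so let $e=\{g,u\}$ with $u\ne g$.

Suppose that there is a second edge $e'$ at $g$. By induction, the conditional
expectation of $F$ given $g\in S$ and the states of $e$ and $e'$ increases in each
of the two states. By FKG, opening $e$ makes $e'$ more likely to be open. The
claim follows.

If $e$ is the only edge at $g$, the claim reduces to
$\nu[F\mid u\in S]\ge\nu[F\mid u\notin S]$ on the graph $G-g$. By induction,
conditioning the edges at $u$ to be closed, one after another, lowers the left
side and raises the right side. Once they are all closed, $S\setminus\{u\}$ is
independent of the state of $u$, and the inequality holds.
\end{proof}

\section{The dynamics}

Let $Y:=(S,A\setminus E(S))$. By \eqref{eq:insert}, the edges of $E(S)$ are
independent under $\nu(\cdot\mid Y)$, with probabilities $p_e$. One CM step draws
$Y$ given $A$ and then a new $A$ given $Y$. Hence $\cm=KK^*$, where
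$KF:=\nu[F(Y)\mid A]$. The chain is reversible, has non-negative spectrum, and has
Dirichlet form
\[
\EE(f)=\nu\bigl[\Var(f(A)\mid Y)\bigr].
\]
The matrix $\hb$ is the average of the $m$ projections $\mu[\,\cdot\mid A\setminus e]$,
so its spectrum is non-negative too.

For a distribution $\rho$ with density $f=\rho/\mu$ define
\[
\II(\rho):=\nu\bigl[\Ent(f\mid Y)\bigr],\qquad
\II_{\rm HB}(\rho):=\sum_{e\in E}\mu\bigl[\Ent(f\mid A\setminus e)\bigr],
\]
where $\Ent(f\mid\cdot)$ is the conditional expectation of $f\log f$ minus
$\bar f\log\bar f$, and $\bar f$ is the conditional mean. The chain rule and
convexity of relative entropy give
\begin{equation}\label{eq:decay}
H(\rho\cm)\le H(\rho)-\II(\rho),\qquad
H(\rho\hb)\le H(\rho)-\II_{\rm HB}(\rho)/m .
\end{equation}
Variance and entropy tensorize over the product measure $\nu(\cdot\mid Y)$, and
forgetting $Y$ can only increase an averaged conditional variance or entropy.
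Therefore
\begin{equation}\label{eq:compare}
\EE(f)\le\sum_{e\in E}\mu\bigl[\Var(f\mid A\setminus e)\bigr],\qquad
\II(\rho)\le\II_{\rm HB}(\rho).
\end{equation}
Comparisons of this type go back to \cite{U,BS1}. Entropy decay of cluster
dynamics was studied through the joint measure in \cite{BCPSV}.

\section{Known results}

For $q\le1$, polynomial-time sampling on all graphs was achieved by Anari, Liu,
Oveis Gharan and Vinzant \cite{ALOV}. For $q=2$, the bound of \cite{GJ} was
recently improved by Feng, Guo and Zhang \cite{FGZ} to $\tmix(\hb)=O(nm\log m)$.
Both papers use the even-subgraph representation, which is special to $q=2$.

On the complete graph, SW needs order $n^{1/4}$ steps at the Ising critical point
\cite{LNNP}, and CM needs $O(\log n\log\log n)$ steps at the critical point for
$1<q<2$ \cite{BSZ}. For $q>2$ the dynamics is exponentially slow in a range of
temperatures \cite{BS1,GLP}. On the $L\times L$ square lattice, HB mixes in
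$O(L^2\log L)$ steps away from the critical point \cite{BS2}. At the critical
point Gheissari and Lubetzky \cite{GL} obtained $L^{O(\log L)}$ for $1<q\le4$.

The closest work in method is the proof by Wu and Yang \cite{WY} that the phase
transition on $\mathbb Z^d$ is continuous for $1<q<2$. They move part of the weight
of an edge at an active root into an external field, compare partition functions
at several multiples of that field, and exploit the asymmetry between active and
inactive clusters. Step~1 in Section~\ref{sec:result} is their field shift
\cite[Lemma~5.2]{WY}, written as a martingale. Their conclusion is a static
correlation inequality. The link with entropy production, the heavy-tailed
mixture that produces \eqref{eq:r}, and the consequences for the dynamics are the
contribution of the present paper. No result of \cite{WY} is assumed.

\chapter{Comparison with shifted measures}

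We define the part of $H(\rho)$ that comes from missing edges and bound it in
terms of $\II(\rho)$.

\section{Explorations}

An \emph{exploration} reveals the states of all edges in an order
$e_1,\dots,e_m$, where $e_t$ is determined by the information $\FF_{t-1}$ from the
earlier steps. It is \emph{admissible} if it consists of consecutive
\emph{stages}, each with a \emph{root} $g\in V$ chosen at its start, such that:
\begin{itemize}
\item[(A1)] Every edge $e_t$ of the stage has an end that is joined to $g$ by edges
already known to be open. Its other end is called $u_t$.
\item[(A2)] At the end of the stage, the revealed edges determine for each $t$ in
the stage whether $u_t$ belongs to the cluster $C_g$ of $g$.
\end{itemize}
The start and the end of a stage must also be determined by the revealed edges.
The basic example is the \emph{cluster exploration}. It takes the first vertex
with an unrevealed edge as its root and reveals all edges that touch the cluster
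of that vertex, one at a time.

Given a distribution $\rho$, put
\[
\pi_t:=\mu(e_t\in A\mid\FF_{t-1}),\qquad a_t:=\rho(e_t\in A\mid\FF_{t-1}).
\]
By the chain rule, $H(\rho)=H_-(\rho)+H_+(\rho)$, where
\[
H_-(\rho):=\rho\Bigl[\sum_t\kl(a_t\|\pi_t)\ind(a_t<\pi_t)\Bigr],\qquad
H_+(\rho):=\rho\Bigl[\sum_t\kl(a_t\|\pi_t)\ind(a_t>\pi_t)\Bigr].
\]
Let $\chi_t$ equal $1$ if the ends of $e_t$ are connected in $A$, and $1/q$
otherwise. Define
\[
d_t:=\rho\bigl[\chi_t\ind(e_t\notin A)\mid\FF_{t-1}\bigr],\qquad
\kappa_v(a,d):=(a+d)\kl\Bigl(\frac a{a+d}\Bigm\|\frac v{1+v}\Bigr),
\]
and, with $v_t:=v_{e_t}$,
\[
j_t:=\kappa_{v_t}(a_t,d_t),\qquad J(\rho):=\rho\Bigl[\sum_tj_t\Bigr].
\]
The quantity $j_t$ measures the failure of the relation $a_t=v_td_t$, which holds
for $\rho=\mu$.

\begin{lemma}\label{lem:J}
For every exploration, $J(\rho)\le q\,\II(\rho)$.
\end{lemma}

\begin{proof}
Extend $\rho$ to $(A,S)$ by activating clusters. Then $\II(\rho)$ is the
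$\rho$-average of the relative entropy of $\rho(\cdot\mid Y)$ with respect to
$\nu(\cdot\mid Y)$. The chain rule along the exploration gives
\[
\II(\rho)=\sum_t\rho\Bigl[\ind(e_t\in E(S))\,
\kl\bigl(\rho(e_t\in A\mid\FF_{t-1},Y)\bigm\|p_{e_t}\bigr)\Bigr].
\]
By convexity, the right side can only decrease if we keep from $Y$ nothing but the
event $e_t\in E(S)$. Given $\FF_{t-1}$, the edge lies in $E(S)$ and is open with
probability $a_t/q$. It lies in $E(S)$ and is closed with probability $d_t/q$. The
$t$th term is therefore at least $\rho[j_t]/q$.
\end{proof}

\section{Technical lemmas}

Let $k(x)$ be the expression in the large parentheses in \eqref{eq:r}. With
$x_0:=\log\frac1{q-1}>0$ we have
\[
k(x)=\frac{\cosh^2(x_0/2)}{\cosh^2((x-x_0)/2)}-1,\qquad k'(0)=\frac{2-q}q>0 .
\]

\begin{lemma}\label{lem:exponent}
Equation \eqref{eq:r} has exactly one solution $r\in(2,3)$. It increases with $q$
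and tends to $2$ as $q\downarrow1$ and to $3$ as $q\uparrow2$.
\end{lemma}

\begin{proof}
The function $k$ is positive on $(0,2x_0)$, negative on $(2x_0,\infty)$, and tends
to $-1$. Hence $\int_0^\infty k(x)\,x\,(2x_0/x)^r\,dx$ is strictly increasing in
$r\in(2,3)$, with limits $-\infty$ and $+\infty$. This gives existence and
uniqueness. For $x>0$, the value $k(x)$ decreases in $q$, which gives
monotonicity. For fixed $r$, the integral in \eqref{eq:r} tends to $+\infty$ as
$q\downarrow1$, and to a negative number as $q\uparrow2$. This gives the limits.
\end{proof}

The centred logarithmic moment generating function of the activation indicator of
a cluster is
\[
\psi(x):=\log\Bigl(1+\frac{e^x-1}q\Bigr)-\frac xq\;\ge0 .
\]
With $\sigma^2:=(q-1)/q^2$ it satisfies $\psi(0)=\psi'(0)=0$ and
$\psi''(-x)=\sigma^2(1+k(x))$. For $\alpha\in(0,1)$ define a measure on
$[1,\infty)$ by
\[
\eta:=(1-\alpha)\cdot(\text{unit mass at }1)+\alpha\,\eta_0,\qquad
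\eta_0(ds):=(r-2)\,s^{-r-1}\,ds .
\]
Its total mass is $|\eta|=1-\alpha(1-\gamma)<1$. Moreover,
\begin{equation}\label{eq:moments}
\int s\,d\eta\le\int s^2\,d\eta=1,\qquad
\int_{s\ge1/y}s^2\,d\eta\ge\alpha\min\{1,y\}^{r-2}\quad(y>0).
\end{equation}
The next lemma is the point at which $q<2$ and the value of $r$ matter.

\begin{lemma}\label{lem:cluster}
There is $\alpha=\alpha(q)\in(0,1)$ such that
$\int\psi(-s\theta)\,\eta(ds)\ge\psi(\theta)$ for all $\theta\ge0$.
\end{lemma}

\begin{proof}
Put $\Delta(x):=\psi(-x)-\sigma^2x^2/2$. Then $\Delta''=\sigma^2k$ and
$|\Delta(x)|\le C\min\{x^3,x^2\}$ for $x\ge0$. Two integrations by parts and
\eqref{eq:r} give $\int_0^\infty\Delta(x)x^{-r-1}dx=0$. Consequently
\[
\int\psi(-s\theta)\,\eta_0(ds)
=\frac{\sigma^2\theta^2}2-(r-2)\,\theta^r\int_0^\theta\Delta(x)\,x^{-r-1}dx
\ge\frac{\sigma^2\theta^2}2-C\theta^3 .
\]
The left side is also non-negative. For $\theta>0$ we have $k(-\theta)<0$, so that
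$\psi(\theta)\le\sigma^2\theta^2/2$, and also $\psi(\theta)\le\theta$. Hence
\[
\int\psi(-s\theta)\,\eta_0(ds)-\psi(\theta)\ge-C\min\{\theta^3,\theta\}.
\]
The function $\psi(-\theta)-\psi(\theta)$ vanishes at $0$ together with its first
derivative. Its second derivative $\sigma^2(k(\theta)-k(-\theta))$ is positive for
$\theta>0$ and has positive slope at $0$. Thus
\[
\psi(-\theta)-\psi(\theta)\ge c\min\{\theta^3,\theta\}.
\]
Choose $\alpha$ with $(1-\alpha)c\ge\alpha C$.
\end{proof}

We fix this $\alpha$ from now on. The last lemma concerns a single edge with
parameter $p$ and $v=p/(1-p)$. For $x<L:=\log(1+v)$ put
\[
\phi_v(x):=-\log\Bigl(1-\frac{e^x-1}v\Bigr)-\frac xv .
\]

\begin{lemma}\label{lem:edge}
Let $0\le b<L$, $y:=b/p$, $a,d\ge0$ and $\delta\in(0,1]$. Then
\begin{itemize}
\item[{\rm(i)}] $\phi_v(b)-\int\phi_v(-sb)\,\eta(ds)\ge\frac\alpha5\min\{1,y\}^{r-2}\phi_v(b)$;
\item[{\rm(ii)}] $b\,(d-a/v)\le\kappa_v(a,d)/\delta+\delta\,a\,\phi_v(b)$;
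\item[{\rm(iii)}] $0\le\phi_v(b)$, and $\phi_v(b)\le2y^2$ if $y\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\phi=\phi_v$. We have
\[
\phi(x)=x^2\int_0^1(1-\tau)\,\phi''(\tau x)\,d\tau,\qquad
\phi''(x)=\frac1{4\sinh^2((L-x)/2)} .
\]
As $\phi''$ is increasing, $\phi(b)\ge b^2\phi''(0)/2$ and
$\phi(\delta b)\le\delta^2\phi(b)$.

(i) Convexity of $\sinh$ and $\coth(L/2)\ge1/p$ give
$\phi''(-z)\le\phi''(0)\,(1+z/(2p))^{-2}$ for $z\ge0$. Therefore
\[
\phi(-sb)\le2s^2\phi(b)\int_0^1\frac{(1-\tau)\,d\tau}{(1+\tau sy/2)^2}.
\]
The integral is at most $1/2$. If $sy\ge1$, it is at most $2-4\log\frac32<\frac25$.
Integrate against $\eta$ and use \eqref{eq:moments}.

(ii) For $x<L$, the numbers $p\,(1-\frac{e^x-1}v)$ and $(1-p)e^x$ are positive and
sum to one. Non-negativity of relative entropy thus gives
\[
\kappa_v(a,d)\ge a\log\Bigl(1-\frac{e^x-1}v\Bigr)+dx=x\,(d-a/v)-a\,\phi(x).
\]
Take $x=\delta b$ and divide by $\delta$.

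(iii) Since $p\le L$, the condition $y\le1/2$ implies $b\le L/2$. Then
$\phi''\le4/L^2$ on $[0,b]$, and $\phi(b)\le2b^2/L^2\le2y^2$.
\end{proof}

\section{The result}\label{sec:result}

\begin{theorem}\label{th:entropy}
For every graph with $n$ vertices, all edge parameters, every admissible
exploration and every distribution $\rho$,
\[
H_-(\rho)\le C\Bigl(\frac{J(\rho)}\delta+n\,\delta^{1/\gamma}\Bigr)
\qquad\text{for all }\delta\in(0,1].
\]
\end{theorem}

\begin{proof}
Both sides are continuous in $\rho$, so we may assume that $\rho$ has full support.

\medskip\noindent\emph{Step 1: the shifted measures.}
Suppose that we are given $\FF_{t-1}$-measurable numbers
$b_t\in[0,\log(1+v_t))$; they are chosen in Step~2. Consider one stage, with root
$g$. Define a field $w_t\colon V\to[0,\infty)$ that is zero at the start of the
stage. When $e_t$ is found closed, increase the field at $u_t$ by $b_t$. When
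$e_t$ is found open, leave it unchanged. Write $w(U)=\sum_{u\in U}w(u)$ and
$\bar\nu_t:=\nu(\cdot\mid\FF_t,\,g\in S)$. For $s\le1$ put
\[
\ell_t(s):=\bar\nu_t\bigl[e^{s\,w_t(S)}\bigr]
\prod_{\tau\le t:\ e_\tau\in A}\Bigl(1-\frac{e^{sb_\tau}-1}{v_\tau}\Bigr)>0,
\]
where $\tau$ runs over the steps of the current stage. At the start of the stage
$\ell(s)=1$.

Let $Z^1$ and $Z^0$ be the contributions of $e_t\in A$ and $e_t\notin A$ to
$\bar\nu_{t-1}[e^{s\,w_{t-1}(S)}]$. By (A1), one end of $e_t$ is surely active.
Hence \eqref{eq:insert} gives
\[
\bar\nu_{t-1}\bigl[e^{s\,w_{t-1}(S)}\ind(e_t\notin A,\ u_t\in S)\bigr]=Z^1/v_t .
\]
The increase of the field therefore changes $Z^0$ into $Z^0+(e^{sb_t}-1)Z^1/v_t$.
It follows that
\begin{equation}\label{eq:ratio}
\frac{\ell_t(s)}{\ell_{t-1}(s)}=
\begin{cases}\pi_t(s)/\pi_t,& e_t\in A,\\[1mm]
(1-\pi_t(s))/(1-\pi_t),& e_t\notin A,\end{cases}
\end{equation}
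where
\[
\pi_t(s):=\Bigl(1-\frac{e^{sb_t}-1}{v_t}\Bigr)\hat\pi_t(s),\qquad
\hat\pi_t(s):=\frac{Z^1}{Z^0+Z^1}.
\]
So $\ell_t(s)$ is the likelihood ratio of an exploration that opens $e_t$ with
probability $\pi_t(s)$. The number $\hat\pi_t(s)$ does not involve $b_t$.
Lemma~\ref{lem:KW}, applied in the minor determined by $\FF_{t-1}$, yields
\begin{equation}\label{eq:order}
\hat\pi_t(s)\le\pi_t\le\hat\pi_t(1)\qquad\text{for }s<0 .
\end{equation}

\medskip\noindent\emph{Step 2: the choice of $b_t$.}
Call step $t$ \emph{idle} if $u_t$ is already joined to $g$ by edges known to be
open. At an idle step put $b_t=0$. There $\pi_t(s)=\pi_t=p_{e_t}$ for all $s$, and
$\kl(a_t\|\pi_t)=j_t$.

At any other step put $b_t=0$ if $a_t\ge\hat\pi_t(1)$. If instead
$a_t<\hat\pi_t(1)$, choose the unique $b_t\in(0,\log(1+v_t))$ for which
$\pi_t(1)=a_t$.

Let $\ell_{\rm end}(s)$ be the value of $\ell_t(s)$ at the end of a stage. By
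\eqref{eq:ratio},
\[
\Gamma(s):=\rho\Bigl[\sum_{\text{stages}}\log\ell_{\rm end}(s)\Bigr]
=\rho\Bigl[\sum_t\Gamma_t(s)\Bigr],\qquad
\Gamma_t(s):=\kl(a_t\|\pi_t)-\kl(a_t\|\pi_t(s)).
\]
Let $s<0$. There are three cases.
\begin{itemize}
\item At an idle step, $\Gamma_t(s)=\Gamma_t(1)=0$.
\item If $b_t>0$, then $\Gamma_t(s)\le\kl(a_t\|\pi_t)=\Gamma_t(1)$.
\item Otherwise $\pi_t(s)\le\pi_t\le\pi_t(1)\le a_t$ by \eqref{eq:order}, so that
$\Gamma_t(s)\le0\le\Gamma_t(1)$.
\end{itemize}
By \eqref{eq:order}, a non-idle step with $a_t<\pi_t$ has $b_t>0$. We conclude that
\begin{equation}\label{eq:Gamma}
H_-(\rho)\le\Gamma(1)+J(\rho),\qquad \Gamma(s)\le\Gamma(1)\quad\text{for }s<0 .
\end{equation}

\medskip\noindent\emph{Step 3: the end of a stage.}
Let $w$ be the final field of a stage and $\mu_{\rm end}$ the conditional
random-cluster measure at that moment. Averaging over the activations gives
\[
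\nu\bigl[e^{s\,w(S)}\mid A,\ g\in S\bigr]
=\exp\Bigl(s\,w(C_g)+\frac sq\,w(V\setminus C_g)+U(s)\Bigr),\qquad
U(s):=\sum_{Q\ne C_g}\psi(s\,w(Q)),
\]
where $Q$ runs over the clusters of $A$. The first two terms in the exponent add
up to $s\sum_tb_t\chi_t\ind(e_t\notin A)$, summed over the stage. By (A2) this sum
is determined by the revealed edges. With
$\Lambda(s):=\log\mu_{\rm end}[e^{U(s)}]$ and $\phi_t:=\phi_{v_t}$ we obtain
\begin{equation}\label{eq:expansion}
\Gamma(s)=s\,\rho\Bigl[\sum_tb_t\Bigl(d_t-\frac{a_t}{v_t}\Bigr)\Bigr]
-\rho\Bigl[\sum_ta_t\,\phi_t(sb_t)\Bigr]
+\rho\Bigl[\sum_{\text{stages}}\Lambda(s)\Bigr].
\end{equation}

Let $\mu'$ be $\mu_{\rm end}$ tilted by $e^{U(1)}$. Its relative entropy with
respect to $\mu_{\rm end}$ is $R:=\mu'[U(1)]-\Lambda(1)\ge0$. Jensen's inequality
gives $\Lambda(-s)\ge\mu'[U(-s)]-R$. We apply Lemma~\ref{lem:cluster} to each
cluster and use $|\eta|\le1$ to get
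\begin{equation}\label{eq:terminal}
\int\Lambda(-s)\,\eta(ds)\ge\mu'[U(1)]-|\eta|R\ge\Lambda(1).
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:Gamma},
\[
(1-|\eta|)\,\Gamma(1)\le\Gamma(1)-\int\Gamma(-s)\,\eta(ds).
\]
Insert \eqref{eq:expansion} on the right. The terms with $\Lambda$ contribute at
most zero, by \eqref{eq:terminal}. The linear term has the coefficient
$1+\int s\,d\eta\le2$ and is bounded by Lemma~\ref{lem:edge}(ii). The terms with
$\phi_t$ are bounded by Lemma~\ref{lem:edge}(i). With $y_t:=b_t/p_{e_t}$ this gives
\[
\alpha(1-\gamma)\,\Gamma(1)\le\frac{2J(\rho)}\delta
+\rho\Bigl[\sum_ta_t\,\phi_t(b_t)
\Bigl(2\delta-\frac\alpha5\min\{1,y_t\}^{r-2}\Bigr)\Bigr].
\]
Suppose first that $\delta$ is so small that
$y_*:=(10\delta/\alpha)^{1/(r-2)}\le1/2$. A summand can be positive only if
$0<y_t<y_*$. By Lemma~\ref{lem:edge}(iii) it is then at most $4\delta y_*^2a_t$.
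An open edge found at a non-idle step joins two components of the revealed open
subgraph, so there are fewer than $n$ such edges. Hence
$\rho[\sum_ta_t\ind(b_t>0)]\le n$, and
\[
\alpha(1-\gamma)\,\Gamma(1)\le\frac{2J(\rho)}\delta+4\delta y_*^2\,n .
\]
Since $1+2/(r-2)=1/\gamma$, the theorem follows from \eqref{eq:Gamma} for small
$\delta$. The remaining values of $\delta$ are bounded below by a constant and are
covered by increasing $C$.
\end{proof}

\chapter{Dynamics on general graphs}

In this chapter we always use the cluster exploration.

\section{The spectral gap}

\begin{theorem}\label{th:gap}
For every graph and all edge parameters, $\lambda(\cm)\ge c\,n^{-\gamma}$ and
$\lambda(\hb)\ge c\,m^{-1}n^{-\gamma}$.
\end{theorem}

Theorem~\ref{th:entropy} sees only one sign of $a_t-\pi_t$. For a bounded function
we recover the other sign by using two opposite perturbations of $\mu$. It is
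convenient to work with functions $F$ of $Y$ and the form
\[
\tilde\EE(F):=\nu\bigl[\Var(F(Y)\mid A)\bigr].
\]
The law of $Y$ given $A$ does not depend on the edge parameters. Therefore
$\tilde\EE(F)$ is a linear function of the measure $\mu$.

\begin{lemma}\label{lem:bounded}
For all edge parameters in the closed cube $[0,1]^E$ and every $F$ with values in
$[0,1]$,
\[
\Var_\nu(F)\le C_1n^\gamma\,\tilde\EE(F)+\tfrac3{128}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that all $p_e\in(0,1)$. Let $f:=\nu[F\mid A]$, and let
$\rho^\pm$ have the densities $1\pm\frac12(f-\mu[f])$, which lie in
$[\frac12,\frac32]$. Put
\[
\zeta_t:=\mu[f\mid\FF_{t-1},\,e_t\in A]-\mu[f\mid\FF_{t-1}].
\]
The martingale decomposition of $f$ gives
$\Var_\mu(f)=\mu[\sum_t\pi_t\zeta_t^2/(1-\pi_t)]$.

The differences $a_t^\pm-\pi_t$ have opposite signs and modulus at least
$\pi_t|\zeta_t|/3$. The ratios $a_t^\pm/\pi_t$ and $(1-a_t^\pm)/(1-\pi_t)$ are at
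most $3$. Since $x\log x-x+1\ge(x-1)^2/6$ on $[0,3]$, we find
\[
\kl(a_t^\pm\|\pi_t)\ge\frac{(a_t^\pm-\pi_t)^2}{6\pi_t(1-\pi_t)}
\ge\frac{\pi_t\zeta_t^2}{54(1-\pi_t)} .
\]
As $\rho^\pm\ge\mu/2$, it follows that
$H_-(\rho^+)+H_-(\rho^-)\ge\Var_\mu(f)/108$.

The entropy of a positive function is at most its variance divided by its mean, so
$\II(\rho^\pm)\le\EE(f)/2$. Moreover,
\[
\EE(f)\le\nu[(f-F)^2]=\tilde\EE(F),\qquad
\Var_\nu(F)=\tilde\EE(F)+\Var_\mu(f).
\]
Theorem~\ref{th:entropy} and Lemma~\ref{lem:J} now give
$\Var_\nu(F)\le C(\tilde\EE(F)/\delta+n\delta^{1/\gamma})$ for all $\delta\in(0,1]$.
Take $\delta$ to be a small multiple of $n^{-\gamma}$.
\end{proof}

The additive constant prevents a direct application to rare events. We deal with
them by decomposing $\mu$ into random-cluster measures under which they are not
rare, in the spirit of localization schemes \cite{CE}.

\begin{lemma}\label{lem:local}
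If $F$ takes values in $[0,1]$ and $\nu(F>0)\le1/2$, then
\[
\nu(F=1)\le\tfrac18\,\nu(F>0)+C_2n^\gamma\,\tilde\EE(F).
\]
\end{lemma}

\begin{proof}
The quantity $\Theta(\mu):=\nu(F>0)$ is linear in $\mu$. When a single parameter
$p_e$ runs through $[0,1]$, the measure $\mu$ runs through a line segment. Starting
from a measure with $\Theta<3/4$, move along this segment in both directions.
Stop as soon as $\Theta=3/4$ or $p_e\in\{0,1\}$. The starting measure is a convex
combination of the two measures reached. Repeat with the next edge for each
measure that still has $\Theta<3/4$.

After at most $m$ rounds, $\mu$ is a convex combination of random-cluster measures
with parameters in $[0,1]^E$. Each of them either has $\Theta=3/4$ or is a point
mass with $\Theta<3/4$. The claimed inequality is linear in $\mu$, so it suffices
to verify it for these measures. For each of them $\nu(F=0)\ge1/4$, and hence
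\[
\Var_\nu(F)\ge\nu(F=0)\,\nu(F=1)\ge\tfrac14\,\nu(F=1).
\]
For a point mass, $\Var_\nu(F)=\tilde\EE(F)$ and we are done. If $\Theta=3/4$, then
Lemma~\ref{lem:bounded} gives
$\nu(F=1)\le4C_1n^\gamma\tilde\EE(F)+\frac3{32}$, and $\frac3{32}=\frac18\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
We use the standard dyadic truncation (see \cite{BCLS}). Let $F\ge0$ satisfy
$\nu(F>0)\le1/2$. For $i\in\mathbb Z$ put
\[
F_i:=\min\{1,(2^{-i}F-1)_+\},\qquad \theta_i:=\nu(F\ge2^i).
\]
Lemma~\ref{lem:local} gives
$\theta_{i+1}\le\theta_i/8+C_2n^\gamma\tilde\EE(F_i)$. For any two states $y,y'$,
\[
\sum_i4^i(F_i(y)-F_i(y'))^2\le(F(y)-F(y'))^2,
\]
and so $\sum_i4^i\tilde\EE(F_i)\le\tilde\EE(F)$. Multiplying the recursion by
$4^{i+1}$ and summing, we get
\[
\nu[F^2]\le4\sum_i4^i\theta_i\le32\,C_2n^\gamma\,\tilde\EE(F).
\]

For a general $F$, subtract a median and apply this to the positive and negative
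parts, whose forms $\tilde\EE$ add up to at most $\tilde\EE(F)$. Thus
$\Var_\nu(F)\le Cn^\gamma\tilde\EE(F)$. For centred $F$ this means
\[
\|KF\|^2=\|F\|^2-\tilde\EE(F)\le(1-cn^{-\gamma})\|F\|^2 .
\]
Since $\cm=KK^*$, the first bound follows. The second follows from the first and
\eqref{eq:compare}.
\end{proof}

\section{Applications}

For the HB dynamics started from the empty configuration, one sign of $a_t-\pi_t$
is all that occurs.

\begin{theorem}\label{th:empty}
On every graph, $\|\hb^t(\varnothing,\cdot)-\mu\|_{\rm TV}\le\eps$ whenever
$\eps\in(0,1)$ and $t\ge Cm\bigl((n/\eps^2)^\gamma+\mathcal L\bigr)$.
\end{theorem}

\begin{proof}
Let $\rho=\hb^t(\varnothing,\cdot)$. By reversibility its density is
$\hb^t(A,\varnothing)/\mu(\varnothing)$. This is a decreasing function of $A$,
because the HB dynamics is monotone for $q\ge1$. The FKG inequality for the
conditional measures shows that $H_+(\rho)=0$. By Theorem~\ref{th:entropy},
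Lemma~\ref{lem:J} and \eqref{eq:compare},
\[
H(\rho)\le C\bigl(\II_{\rm HB}(\rho)/\delta+n\delta^{1/\gamma}\bigr)
\qquad\text{for all }\delta\in(0,1].
\]
Apply \eqref{eq:decay}, Lemma~\ref{lem:iterate} with $M=m$ and $N=n$, and
Pinsker's inequality.
\end{proof}

Testing the spectral gap on the number of edges, as Li and Sokal \cite{LS} did for
SW, bounds the specific heat.

\begin{corollary}
On every graph, $\Var_\mu|A|\le Cn^\gamma\,\mu[\,|A|\,]$.
\end{corollary}

\begin{proof}
We have $\EE(|A|)=\nu[\sum_{e\in E(S)}p_e(1-p_e)]\le\mu[\,|A|\,]$. Now use
Theorem~\ref{th:gap}.
\end{proof}

\chapter{Rapid mixing in two dimensions}

On a planar graph, a surplus of open edges is a deficit of open dual edges. We
find an exploration that is admissible for the graph and for its dual at the same
time. Theorem~\ref{th:entropy} then controls both $H_-$ and $H_+$.

\section{Planar and dual graphs}

Fix a connected plane graph $G$ and let $G^\dag$ be its dual. Both have at most
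$m+1$ vertices. The dual configuration $A^\dag$ consists of the duals of the closed
edges. If $A$ has law $\mu$, then $A^\dag$ has the random-cluster law on $G^\dag$
with the same $q$ and with $v_e^\dag=q/v_e$. For every edge $e$, exactly one of the
following holds: its ends are connected in $A\setminus e$, or its two faces are
connected in $A^\dag\setminus e^\dag$. For these facts, and for the loops below,
see \cite[Ch.~6]{Gr}.

A \emph{corner} is the angle between two consecutive edge ends at a vertex. It
belongs to one vertex and one face. From a corner, turn counterclockwise around
its vertex until an edge $e$ is met. If $e$ is closed, cross it and pass to the
next corner at the same vertex. If $e$ is open, follow it to the next corner in
the same face. The orbits of this rule are the \emph{loops} of $A$. Each loop is
the common boundary of one cluster and one dual cluster. It contains every corner
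whose vertex lies in that cluster and whose face lies in that dual cluster.

The \emph{loop exploration} proceeds in stages. Each stage takes the first corner
not yet visited and traces its loop, revealing each edge when it is first met.

\begin{lemma}\label{lem:loops}
The loop exploration is admissible for $G$ and for $G^\dag$.
\end{lemma}

\begin{proof}
Take the vertex of the starting corner as the root $g$. The vertex of the current
corner is joined to $g$ by open edges along the traced part of the loop, which is
(A1). Suppose that $e_t$ is met from a corner in the face $f$. The other end $u_t$
also has a corner in $f$, and this corner lies on the loop if and only if
$u_t\in C_g$. The whole loop is known at the end of the stage, which gives (A2).
For $G^\dag$, exchange the roles of vertices and faces.
\end{proof}

Let $J^\dag(\rho)$ and $\II^\dag(\rho)$ denote $J$ and $\II$ for the dual model and
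the law of $A^\dag$, with the same exploration. The quantity $H_-$ of the dual
model is $H_+(\rho)$. Applying Theorem~\ref{th:entropy} twice, we get
\begin{equation}\label{eq:two}
H(\rho)\le C\Bigl(\frac{J(\rho)+J^\dag(\rho)}\delta+m\,\delta^{1/\gamma}\Bigr)
\qquad\text{for all }\delta\in(0,1].
\end{equation}

\section{Dynamics on planar graphs}

To use \eqref{eq:two} for CM, we must bound $J^\dag$ by the entropy production of
the primal chain. Call $\rho$ \emph{lumped} if its density $\rho/\mu$ depends only
on the partition of $V$ into clusters.

\begin{lemma}\label{lem:dual}
If $\rho$ is lumped, then $J^\dag(\rho)\le q^2J(\rho)$.
\end{lemma}

\begin{proof}
We first record two properties of $\kappa_v$. With $h(a,b):=a\log(a/b)-a+b\ge0$ we
have $\kappa_v(a,d)=\min_{z>0}\,[h(a,vz)+h(d,z)]$. Since $h(qd,qz)=q\,h(d,z)$,
\begin{equation}\label{eq:k1}
\kappa_{q/v}(qd,a)\le q\,\kappa_v(a,d).
\end{equation}
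Next, for $a,d\ge0$, the function $s\mapsto\kappa_v(v+sa,1+sd)$ vanishes at $0$
together with its derivative. Its second derivative is
\[
\frac{(a-vd)^2}{(v+sa)(1+sd)(1+v+sa+sd)},
\]
which is non-increasing in $s\ge0$. Hence $s^{-2}\kappa_v(v+sa,1+sd)$ is
non-increasing. Setting $s=1/\tau$ and using homogeneity, we see that
\begin{equation}\label{eq:k2}
\tau\mapsto\tau\,\kappa_v(a+v\tau,\,d+\tau)\quad\text{is non-decreasing.}
\end{equation}

Fix a step $t$ and work under $\rho(\cdot\mid\FF_{t-1})$, with $v=v_t$. Let $a$ and
$qd$ be the probabilities that $e_t$ is open and closed, respectively, while its
ends are not connected in $A\setminus e_t$. Let $\tau$ be the probability that
$e_t$ is closed and its ends are connected. Adding $e_t$ to such a configuration
does not change the partition. Because $\rho$ is lumped, the probability that
$e_t$ is open and its ends are connected in $A\setminus e_t$ is therefore $v\tau$.
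By the dichotomy recalled above,
\[
j_t=\kappa_v(a+v\tau,\,d+\tau),\qquad
j_t^\dag=\kappa_{q/v}(qd+\tau,\,a+v\tau/q).
\]
Now \eqref{eq:k1} and \eqref{eq:k2} give
$j_t^\dag\le q\,\kappa_v(a+v\tau/q,\,d+\tau/q)\le q^2j_t$.
\end{proof}

\begin{theorem}\label{th:planar}
For every connected planar graph and all edge parameters,
\[
\tmix(\cm)\le C\,(m^\gamma+\mathcal L)\qquad\text{and}\qquad
\tmix(\hb)\le C\,m\,(m^\gamma+\mathcal L).
\]
\end{theorem}

\begin{proof}
The functional $\II_{\rm HB}$ is the same for $G$ and $G^\dag$. By
Lemma~\ref{lem:J} and \eqref{eq:compare}, applied to both graphs,
$J+J^\dag\le2q\,\II_{\rm HB}$. The bound for HB now follows from \eqref{eq:two},
\eqref{eq:decay}, Lemma~\ref{lem:iterate} with $M=N=m$, and Pinsker's inequality.

For CM, fix a starting state $A_0$. Let $\rho_0$ be $\mu$ conditioned on having the
same partition as $A_0$. It is lumped, and $H(\rho_0)\le\log(1/\mu_{\min})$. The
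partition after a CM step depends on the old configuration only through the old
partition. Hence $\cm$ maps functions of the partition to functions of the
partition. By reversibility, every $\rho_t:=\rho_0\cm^t$ is lumped. From
\eqref{eq:two} and Lemmas~\ref{lem:dual} and~\ref{lem:J},
\[
H(\rho_t)\le C\bigl(\II(\rho_t)/\delta+m\,\delta^{1/\gamma}\bigr)
\qquad\text{for all }\delta\in(0,1].
\]
By \eqref{eq:decay} and Lemma~\ref{lem:iterate} with $M=1$ and $N=m$, we have
$H(\rho_t)\le1/100$ once $t\ge C(m^\gamma+\mathcal L)$.

Finally, couple the chains started from $A_0$ and from $\rho_0$ by using the same
activations and the same new edges. Their partitions always agree. Once a vertex
has been active, all edges at that vertex agree from then on. In each step a given
vertex is active with conditional probability $1/q>1/2$. The two chains therefore
differ at time $t$ with probability at most $n2^{-t}$, and
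\[
\|\cm^t(A_0,\cdot)-\mu\|_{\rm TV}\le n2^{-t}+\sqrt{1/200}.
\]
Since $n\le m+1$, this is below $1/(2e)$ after increasing $C$.
\end{proof}

\section{Rapid mixing on the square lattice}

The $L\times L$ box of $\mathbb Z^2$ is planar and has $m=2L(L-1)$ edges. It remains
planar when its boundary vertices are identified. For uniform $p$ we thus obtain
the following.

\begin{corollary}
Let $1<q<2$ and $p\in(0,1)$. On the $L\times L$ square lattice with free or wired
boundary condition,
\[
\tmix(\cm)=O(L^{2\gamma(q)})\qquad\text{and}\qquad
\tmix(\hb)=O(L^{2+2\gamma(q)}).
\]
This includes the critical point $p=\sqrt q/(1+\sqrt q)$.
\end{corollary}

\begin{remark}
The proof does not extend to $q=2$. There $\psi$ is even and $k<0$ on $(0,\infty)$,
and Lemma~\ref{lem:cluster} fails for every $\alpha>0$. Planarity is used only to
bound $H_+$. A bound like Theorem~\ref{th:entropy} for $H_+$ on arbitrary graphs
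would give $\tmix(\cm)=O(n^\gamma+\mathcal L)$ in general. We leave this open.
\end{remark}

\end{document}
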